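\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\del}{\partial}
\newcommand{\IP}[1]{\langle #1\rangle}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Pic}{Pic}

\title{Levi-flat structures on 7-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth codimension-one foliation of $S^7$ by complex threefolds, that is, a Levi-flat CR structure. The leaves carry a smooth family of K\"ahler metrics, and the same holds for every exotic 7-sphere. The foliations are obtained by a $C^\infty$ logarithmic transform from a loop of projective threefolds fibred by Jacobians of genus two curves.
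\end{abstract}

\section*{Introduction}

A Levi-flat CR structure on a manifold of dimension $2n+1$ is a smooth foliation by complex manifolds of dimension $n$. The Reeb foliation provides one on $S^3$. Every odd-dimensional sphere has a complex hyperplane field, and also a foliation of codimension one \cite{La,Du,Ta}, so neither of the evident obstructions is present. Deciding which spheres have a Levi-flat structure is the odd-dimensional counterpart of Hopf's problem on complex structures.

Meersseman and Verjovsky \cite{MV} published a construction on $S^5$, but later showed that their foliation lives on a different manifold, which fibres over the circle \cite{MVc}. Mitsumatsu \cite{Mi} proved that Lawson's foliation of $S^5$ has a leafwise symplectic form, and Kasuya, Kodama, Mitsumatsu and Mori \cite{KKMM} recovered this from a singular torus fibration $S^5\to S^3$. Hopf's problem itself has recently been answered by Alp\"oge's threefold fibred by complex 2-tori; see \cite{En}. We do not use that result, and $S^6$ cannot be a leaf in $S^7$ by Reeb stability. We know of no earlier Levi-flat structure on any homotopy 7-sphere.

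In this article, we prove that $S^7$ admits a Levi-flat CR structure of class $C^\infty$. More precisely, Theorem~\ref{main} states that each of the 28 oriented homotopy 7-spheres has a smooth codimension-one foliation by K\"ahler manifolds.

The plan comes from the work of Cavalcanti and Gualtieri \cite{CG} on generalized complex 4-manifolds. They remove a smooth fibre from an elliptic surface and regard the resulting end as a cylinder with translation invariant geometry, which they close up by collapsing a circle other than the meridian. The circle is chosen to suit the vanishing cycles, so that thimbles close up to spheres which account for all the unwanted homology. These spheres are then blown down. A link between their surgery and symplectic foliations has been described by Crainic in lectures on joint work with Cavalcanti; see also \cite{Wi}.

We carry out both steps for a loop of projective threefolds fibred by abelian surfaces. Once a smooth fibre is removed, the threefolds spiral onto a compact complex torus, as in \cite{La,MV}. We show that any circle in this torus can be collapsed while keeping the leaves K\"ahler. The role of blowing down is played by monodromy. The difficulty is that only the monodromy of actual algebraic families is available. For the Jacobians of the curves $y^2=p(x)-q(t)$, with $\deg p=5$ and $\deg q=10$, we find degenerations with vanishing cycles $T^2\times S^2$ and $S^3$. Forty of them remove all the homology except for two classes in each of the degrees 2 and 4, and the logarithmic transform removes these.

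The paper is organized as follows. In Section~\ref{sec:fol} we show that any two flat K\"ahler tori can be joined by a foliated cylinder. In Section~\ref{sec:log} we deduce the logarithmic transform and use it to foliate certain open books. Section~\ref{sec:jac} describes the Jacobian fibrations, and Section~\ref{sec:van} finds their vanishing cycles. The last section assembles the spheres. The smooth structure is adjusted in the Appendix. Homology has integer coefficients throughout.

\section{K\"ahler foliations}\label{sec:fol}

\begin{definition}
A \emph{Levi-flat structure} on a manifold is a $C^\infty$ foliation $\F$ of codimension one, together with a $C^\infty$ complex structure $J$ on the bundle $T\F$ which is integrable on each leaf. It is a \emph{K\"ahler foliation} if we are also given a $C^\infty$ section $\omega$ of $\wedge^2T^*\F$ which is a K\"ahler form on each leaf. Boundary components are required to be leaves.
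\end{definition}

Let $\T=\R^6/\Z^6$. A \emph{frame} is a real linear isomorphism $\Phi:\R^6\to\C^3$. It pulls the standard structure of $\C^3$ back to a translation invariant K\"ahler structure on $\T$, and every such structure arises in this way.

\begin{definition}
Suppose that a boundary component of a 7-manifold is identified with $\T$. A K\"ahler foliation has \emph{type $\Phi$} along it if, in some collar $\T\times[0,\varepsilon)$, the triple $(T\F,J,\omega)$ agrees to infinite order along the boundary with that of the product foliation with leaves $(\T,\Phi)$. To compare $J$ and $\omega$, we identify $T\F$ with $T\T$ by projection.
\end{definition}

Two K\"ahler foliations of the same type glue along $\T$ to a K\"ahler foliation, because all the tensors involved have the same Taylor series on the two sides. This is the tame gluing of \cite{MV,Mi}.

\begin{ex}\label{reeb}
On $S^1\times D^2$, let $\sigma$ be the coordinate on the circle and $r$ the radius on the disc. Let $\mu(r)$ be positive for $r<1$, constant near $0$, and zero to infinite order at $1$. The kernel of $\mu\,d\sigma+r\,dr$ is a Reeb foliation. Orient it, and choose a leafwise metric which near the boundary is pulled back from a flat metric on $S^1\times\del D^2$. The leaves are surfaces, so this is a K\"ahler foliation. Its product with a flat complex 2-torus is a K\"ahler foliation of $T^5\times D^2$ which has type $\Phi$ for some frame $\Phi$.
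\end{ex}

The type can be changed at will.

\begin{proposition}\label{cyl}
For any frames $\Phi_0,\Phi_1$, there is a K\"ahler foliation of $\T\times[0,1]$ with type $\Phi_i$ along $\T\times\{i\}$. It has finitely many compact leaves, all of them complex tori.
\end{proposition}

\begin{proof}
The group $GL(6,\R)$ is generated by elementary matrices, each of which fixes a hyperplane pointwise. By stacking cylinders, we may therefore assume that $\Phi_0$ and $\Phi_1$ agree on a hyperplane $H\subset\R^6$.

Choose $e\notin H$ and a sign $\epsilon$ such that $\Phi_0(e)$ and $\epsilon\Phi_1(e)$ lie on the same side of $\Phi_0(H)$. Join these vectors by a smooth path $c(r)$, $r\in[0,1]$, which avoids $\Phi_0(H)$ and is constant near both ends. Let $\lambda(r)$ equal $1$ near $0$ and $\epsilon$ near $1$. Let $\mu(r)$ be positive on $(0,1)$ and zero to infinite order at both ends. The vector field
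\[
Z=\lambda(r)\,e+\mu(r)\,\del_r
\]
is nowhere tangent to $H$ and commutes with the constant vector fields in $H$. Hence $T\F=H\oplus\R Z$ is integrable. No interior leaf is compact, since $Z(r)>0$ there.

Define a leafwise $\C^3$-valued 1-form $\Phi$ by $\Phi|_H=\Phi_0|_H$ and $\Phi(Z)=c(r)$. It is an isomorphism $T\F\to\C^3$ at each point. It is leafwise closed, because the fields commute, $\Phi|_H$ is constant, and $c(r)$ is constant along $H$. Its local primitives are charts on the leaves which differ by translations, so $\Phi$ defines a K\"ahler foliation. Near $r=i$ the form $\Phi$ is the restriction of the pullback of $\Phi_i$, and $T\F$ agrees with $T\T$ to infinite order along $r=i$.
\end{proof}

\section{$C^\infty$ log transform}\label{sec:log}

The following is the foliated counterpart of the surgery in \cite[Section 4]{CG}.

\begin{theorem}\label{fill}
Let $W$ be a compact 7-manifold with a K\"ahler foliation of some type along $\del W=\T$. For any isomorphism of groups $\Psi:\T\to T^5\times\del D^2$, the foliation extends to a K\"ahler foliation of $W\cup_\Psi(T^5\times D^2)$.
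\end{theorem}

\begin{proof}
Foliate $T^5\times D^2$ as in Example~\ref{reeb}. Its boundary structure pulls back under $\Psi$ to one given by a frame. Insert the cylinder of Proposition~\ref{cyl} between the two pieces.
\end{proof}

We obtain $W$ from algebraic geometry. Let $\U$ be a complex manifold and $\pi:\X\to\U\times\C P^1$ a projective morphism such that
\begin{itemize}
\item[a)] $\X\to\U$ is a submersion whose fibres $\overline X_f$, $f\in\U$, are connected threefolds;
\item[b)] near $\U\times\{\infty\}$, the map $\pi$ is a family of abelian surfaces with zero section, and over $\U\times\{\infty\}$ it is a constant family with fibre $A$.
\end{itemize}
Write $X_f=\overline X_f\setminus A$, and let $t=e^{2\pi(s+i\sigma)}$ be the coordinate on $\C P^1$. Continuation from $t=\infty$ identifies the period lattices of nearby fibres with $H_1(A)$, and so identifies these fibres with $A$ as real Lie groups. Thus the end of $X_f$ has coordinates $(\mathbf x,\sigma,s)$, with $\mathbf x\in A$, $\sigma\in\R/\Z$ and $s$ large.

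Fix a base point $f$, and let $P$ be the part of $X_f$ over a large closed disc. Then $\del P=A\times S^1$. Every loop in $\U$ has a monodromy which is the identity in these coordinates for large $s$. The monodromies form a group
\[
\Gamma\subset\pi_0\mathrm{Diff}(P,\del P).
\]
For any diffeomorphism $\varphi$ of $P$ which is the identity near the boundary, let $W_\varphi$ be its mapping torus and let
\[
Y(P,\varphi)=W_\varphi\cup(\del P\times D^2)
\]
be the associated open book.

\begin{proposition}\label{spiral}
If $\varphi\in\Gamma$, then $W_\varphi$ has a K\"ahler foliation of some type along $\del W_\varphi=A\times S^1\times S^1$. The boundary is its only compact leaf.
\end{proposition}

\begin{proof}
Let $\theta\in\R/\Z$ parametrize a smooth loop with monodromy $\varphi$. The union of the threefolds $X_\theta$ is a Levi-flat manifold diffeomorphic to the interior of $W_\varphi$.

We first choose the metric. A relatively ample line bundle has, locally over $\U\times\C P^1$, Hermitian metrics whose curvature is positive on $\ker d\pi$. Patch their logarithms by a partition of unity on the base. On $\ker d\pi$ the resulting curvature is a convex combination of the local ones. We obtain a smooth family of closed $(1,1)$-forms $\alpha_\theta$ on $\overline X_\theta$, positive on $\ker d\pi$.

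Let $\omega_A$ be the average of $\alpha_\theta|_A$ under translations. It is positive, and it is independent of $\theta$ because its class is integral. By Hodge theory, $\omega_A=\alpha_\theta|_A+i\del\bar\del h_\theta$ with $h_\theta$ smooth in $\theta$. Replace $\alpha_\theta$ by $\alpha_\theta+i\del\bar\del(\chi(t)h_\theta(\mathbf x))$, where $\chi$ is a cutoff function equal to $1$ near $t=\infty$. If the support of $\chi$ is small, positivity on $\ker d\pi$ is preserved, again by convexity. Now $\alpha_\theta|_A=\omega_A$.

Let $\nu$ be an area form on $\C$ equal to $ds\wedge d\sigma$ for large $s$. It dominates a positive multiple of the Fubini--Study form. By compactness,
\[
\omega_\theta=\alpha_\theta+K\pi^*\nu
\]
is a K\"ahler form on every $X_\theta$ once the constant $K$ is large.

Next we attach the boundary. Put $\zeta=1/t$. On the end of $X_\theta$, local holomorphic coordinates are $\zeta$ and $\Pi(\zeta,\theta)\mathbf x$, where the period matrix $\Pi$ is smooth, is holomorphic in $\zeta$, and can be normalized to have a fixed value $\Pi_A$ at $\zeta=0$. So the $(1,0)$-forms are spanned by $ds+i\,d\sigma$ and the components of $\Pi\,d\mathbf x$. Replace $(s,\theta)$ by coordinates $(r,\vartheta)$, where
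\[
s=e^{1/r},\qquad \vartheta=\theta+s\pmod 1,
\]
and add the torus $r=0$. This gives $W_\varphi$, with boundary coordinates $(\mathbf x,\sigma,\vartheta)$. We have
\[
T\F=\ker\big(dr+r^2e^{-1/r}d\vartheta\big),\qquad ds=d\vartheta\ \text{ on }T\F.
\]

Suppose that a smooth function of $(\mathbf x,\zeta,\theta)$ vanishes at $\zeta=0$. All its derivatives in $(\mathbf x,\sigma,s,\theta)$ are $O(e^{-2\pi s})$, while each derivative of $s(r)$ is bounded by a power of $s$. So in the new coordinates the function extends smoothly and vanishes to infinite order at $r=0$. This applies to $\Pi-\Pi_A$. Since $d\zeta=-2\pi\zeta(ds+i\,d\sigma)$, it also applies to the coefficients of $\alpha_\theta-\omega_A$ in the coframe $d\mathbf x,d\sigma,ds$.

Hence the structure agrees to infinite order with the translation invariant one whose $(1,0)$-forms are $\Pi_Ad\mathbf x$ and $d\vartheta+i\,d\sigma$, and whose K\"ahler form is $\omega_A+K\,d\vartheta\wedge d\sigma$.
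\end{proof}

For $u\in H_1(A)$, define a diffeomorphism $\beta_u$ of $P$, supported in a collar $\del P\times[0,1]$, by
\[
\beta_u(\mathbf x,\sigma,r)=(\mathbf x+\chi(r)u,\sigma,r),
\]
where $\chi$ now equals $0$ near $r=0$ and $1$ near $r=1$.

\begin{theorem}\label{book}
For $\varphi\in\Gamma$ and $u\in H_1(A)$, the manifold $Y(P,\beta_u\varphi)$ has a K\"ahler foliation with finitely many compact leaves, all of them complex tori.
\end{theorem}

\begin{proof}
The map $\beta_u$ is isotopic to the identity by an isotopy which translates $\del P$ once around the loop $\pm u$. This gives a diffeomorphism $W_{\beta_u\varphi}\cong W_\varphi$ whose boundary value is $(\mathbf x,\sigma,\theta)\mapsto(\mathbf x\pm\theta u,\sigma,\theta)$. Now apply Proposition~\ref{spiral} and Theorem~\ref{fill}.
\end{proof}

\section{Jacobian fibrations}\label{sec:jac}

For a monic quintic $h$, let $C_h$ be the curve $y^2=h(x)$, completed by one smooth point $\infty$. It is integral of arithmetic genus two. Its \emph{compactified Jacobian} $\overline J_h$ is the moduli space of torsion-free sheaves of rank one and degree zero. We use the following standard facts.
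\begin{enumerate}
\item A flat projective family of such curves, with its section $\infty$, gives a flat projective family of compactified Jacobians, compatibly with base change. The line bundles form an open subset $\Pic^0$, which is a smooth family of groups acting by tensor product \cite{AIK,AK}.
\item The orbits of $\Pic^0(C_h)$ correspond to the monic polynomials $k$ with $k^2\mid h$. The orbit of $k$ consists of the sheaves which, on the affine curve, are locally isomorphic to the ideal $(k,y)$. It is isomorphic to $\Pic^0(C_{h/k^2})$, and the action on it is by pullback of line bundles \cite{Ba,Be}.
\item The relative Abel map, which sends a subscheme $D$ of length two to $I_D(2\infty)$, has fibres $\mathbb P\mathrm{Hom}(I_D,\mathcal O)$. It is an open embedding on the locus of those $D$ on which no nonzero section of the dualizing sheaf vanishes \cite{AK}.
\end{enumerate}

The sections of the dualizing sheaf are $(a+bx)\,dx/y$. So the last fact applies to the subschemes with ideal $(U(x),y-R(x))$, where
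\[
U=(x-m)^2-\delta,\qquad R=\xi(x-m)+\eta,\qquad U\mid h-R^2 .
\]
These form \emph{Mumford's chart} \cite{Mu}. Where $\delta\ne0$, the chart is locally the space of pairs of points $(x_1,y_1),(x_2,y_2)$ of the curve with $x_1\neq x_2$. Every orbit meets the chart: take the subscheme defined by $(k,y)$ and add $2-\deg k$ general points. Local sections of $\Pic^0$ act by local automorphisms over the base, so local questions can be settled in the chart.

For $p=x^5+b_2x^3+b_3x^2+b_4x+b_5$, let
\[
w:Q_p\longrightarrow\C
\]
be the family whose fibre over $w$ is $\overline J_{p-w}$. Expand $p-w-R^2$ in powers of $x-m$ and reduce modulo $U$. The constant term determines $w$. The linear term shows that the chart of $Q_p$ is the hypersurface $2\xi\eta=p'(m)+\frac16p'''(m)\delta+\delta^2$ in $\C^4$, that is,
\begin{equation}\label{A3}
2\xi\eta=\big(\delta+5m^2+\tfrac12b_2\big)^2-20m^4-2b_2m^2+2b_3m+b_4-\tfrac14b_2^2 .
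\end{equation}
Where $\delta\ne0$, it can also be written as
\begin{equation}\label{pairs}
w=p(x_1)-y_1^2=p(x_2)-y_2^2 .
\end{equation}

Suppose now that $p$ has four distinct nonzero critical values $c_1,\dots,c_4$. Let $F$ be the fibre of $Q_p$ over $0$, and put
\[
V=H_1(F)=H^1(C_p)\cong H_1(C_p),
\]
with its intersection form $\IP{\cdot,\cdot}$. Then $H_n(F)=\wedge^nV$. Choose simple paths $\gamma_i$ from $0$ to $c_i$, disjoint except at $0$, and let $v_i\in V$ be the vanishing cycles of the family of curves. Each $v_i$ is primitive, because the nodal curves are irreducible.

\begin{lem}\label{thimble}
The threefold $Q_p$ is smooth. The critical locus of $w$ over $c_i$ is a 2-torus $T_i$, with a neighbourhood diffeomorphic to the product of $T_i$ and a ball in $\C^2$, in which $w-c_i=z_1z_2$. The thimble over $\gamma_i$ is $T_i\times D^2$, and the boundary map identifies its relative homology in degree $n+1$ with
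\[
E_i^n=v_i\wedge\big(\wedge^{n-1}v_i^\perp\big)\subset\wedge^nV .
\]
\end{lem}

\begin{proof}
The map $w$ is a submersion along $\Pic^0$. The only other orbit over $c_i$ is $T_i$, a copy of the Jacobian of the normalized curve. In \eqref{pairs}, take the first point near the node and the second near a smooth point. This shows that $Q_p$ is smooth along $T_i$, and that $w$ is critical there with nondegenerate normal Hessian.

The exponential map of the family $\Pic^0$ has the integral first cohomology of the curves as its kernel. Over a small disc about $c_i$, the sections of this kernel form the group $H^1(C_{p-c_i})=v_i^\perp$. Hence the real 3-torus $G=(v_i^\perp\otimes\R)/v_i^\perp$ acts on $Q_p$ over the disc by biholomorphisms preserving $w$. On smooth fibres it acts freely, by translations. Pullback to the first cohomology of the normalization is onto, with kernel $\Z v_i$. So $G$ acts transitively on $T_i$, with stabilizer the circle $\R v_i/\Z v_i$.

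Choose a holomorphic slice transverse to $T_i$ and invariant under this circle. By the equivariant Morse lemma, it has coordinates in which $w-c_i=z_1z_2$ and the circle acts with opposite weights. The weights are $\pm1$ by freeness. Sweeping out the slice by a complementary 2-torus in $G$ gives the product neighbourhood. The boundary of the thimble is then an orbit of $G$, and $\del D^2$ represents $\pm v_i$. This proves the last assertion.
\end{proof}

By Morse--Bott theory, $Q_p$ is homotopy equivalent to the union of $F$ and the four thimbles.

We now specify $p$. Call a quintic \emph{binodal} if it has four distinct critical points and exactly three critical values. For generic real $a<x'<x''$ and small $\varepsilon>0$, the quintic
\[
p_*=(x-a)(x-x')^2(x-x'')^2-\varepsilon
\]
is binodal and has five real roots. Translate $x$ to remove the term in $x^4$. Let $p$ be a real quintic of the same form, very close to $p_*$, with distinct critical values. The rescaling $p(x)\mapsto\lambda^5p(x/\lambda)$ lets us assume that both are as close to $x^5$ as we wish.

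Number the critical points of $p$ from left to right. Then $c_1,c_3>0$, while $c_2,c_4<0$ are close to each other. Let $\gamma_i$ follow the real axis, slightly displaced so that the paths are disjoint. Then $v_i$ is the circle lying over the interval between the $i$-th and $(i+1)$-st roots of $p$. With suitable orientations, the $v_i$ form a basis of $V$ with
\[
\IP{v_i,v_{i+1}}=1,\qquad \IP{v_i,v_j}=0\quad\text{for }|i-j|>1 .
\]
Write $v_{ij}=v_i\wedge v_j$, and let $\Omega\in\wedge^2V$ be the bivector dual to the intersection form. Then $E_i^1=\Z v_i$ and $E_i^3=\Z\,v_i\wedge\Omega$, while the $E_i^2$ have the bases
\begin{equation}\label{E2}
\begin{aligned}
E_1^2&:\ v_{13},\ v_{14}; &\qquad E_2^2&:\ v_{24},\ v_{23}-v_{12};\\
E_3^2&:\ v_{13},\ v_{34}-v_{23}; &\qquad E_4^2&:\ v_{14},\ v_{24}.
\end{aligned}
\end{equation}
Since wedge product with $\Omega$ is an isomorphism $V\to\wedge^3V$, we get
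\begin{equation}\label{sums}
\textstyle\bigoplus_iE_i^1=V,\qquad \bigoplus_iE_i^3=\wedge^3V,\qquad \wedge^2V\big/\sum_iE_i^2\cong\Z,
\end{equation}
where the last isomorphism is $a\wedge b\mapsto\IP{a,b}$. The exact sequence of $(Q_p,F)$ now gives
\begin{equation}\label{H3Q}
H_3(Q_p)=\ker\big(\textstyle\bigoplus_iE_i^2\to\wedge^2V\big)\cong\Z^3 .
\end{equation}
By \eqref{E2}, the projection $H_3(Q_p)\to E_1^2$ is onto.

It turns out that all of \eqref{H3Q} comes from one isolated singularity. By \eqref{A3}, the threefold $Q_{x^5}$ has a single singular point, of type $A_3$, and $(b_2,b_3,b_4)$ parametrize its miniversal deformation. Fix a small disc $\Delta$ about $w=0$ and a Milnor ball lying over its interior. For quintics near $x^5$, the critical values lie in $\Delta$ and the threefold is smooth outside this ball. Let $M\subset Q_p$ be the Milnor fibre.

A singular point of \eqref{A3} with $\delta=0$ requires $p'(m)=p''(m)=p'''(m)=0$. By \eqref{pairs}, the other singular points correspond to pairs of distinct critical points with equal values. So a binodal quintic gives a threefold with exactly one singular point, a node, and the binodal quintics are open and dense in the irreducible discriminant of \eqref{A3}.

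By a \emph{vanishing sphere} in $M$ we mean the vanishing cycle along a path of quintics near $x^5$ which starts at $p$ and meets the discriminant only at its end, in a binodal quintic. We recall from \cite[Chapters 2 and 3]{AGV} that the Dehn twists along vanishing spheres generate the geometric monodromy group of the singularity, and that $H_3(M)\cong\Z^3$ has a basis of vanishing spheres. The monodromy group permutes their classes transitively up to sign, so each of them belongs to such a basis.

\begin{lem}\label{milnor}
The map $H_3(M)\to H_3(Q_p)$ is an isomorphism. There are vanishing spheres $S',S''$ whose classes project to a basis of $E_1^2$.
\end{lem}

\begin{proof}
We may restrict both families to $\Delta$. Collapsing $M$ in $Q_p$ gives the same space as collapsing the Milnor ball in $Q_{x^5}$, where it meets the threefold in a cone. Hence $H_3(Q_p,M)=H_3(Q_{x^5})=H_3(\overline J_{x^5})$. The variety $\overline J_{x^5}$ is stratified by three orbits, which are $\C^2$, $\C$ and a point, so its odd homology vanishes. Thus $H_3(M)\to H_3(Q_p)$ is a surjection between free groups of rank three.

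Let $S$ be the vanishing sphere along a short path from $p$ to $p_*$. It lies over a small disc containing $c_2$ and $c_4$, and hence over a thin neighbourhood of the real segment from these points to $0$. The part of $Q_p$ over this neighbourhood is homotopy equivalent to $F$ with the second and fourth thimbles. So $S$ projects to zero in $E_1^2$. Complete it to a basis $S,S',S''$ of vanishing spheres. Since the projection to $E_1^2\cong\Z^2$ is onto, the images of $S',S''$ form a basis.
\end{proof}

\section{Vanishing cycles}\label{sec:van}

Let $\mathcal A$ be the affine space of polynomials
\[
f(x,t)=x^5-t^{10}+a_2(t)x^3+a_3(t)x^2+a_4(t)x+a_5(t),\qquad\deg a_j<2j .
\]
The substitution $x=t^2\tilde x$, $y=t^5\tilde y$ extends the curves $y^2=f(x,t)$ to a family over $\mathcal A\times\C P^1$, which along $t=\infty$ is the fixed smooth curve $\tilde y^2=\tilde x^5-1$. Let $\X$ be its relative compactified Jacobian, and let $\U\subset\mathcal A$ be the open set on which $\overline X_f$ is smooth. Over $\U$, conditions a) and b) of Section~\ref{sec:log} hold.

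Fix a monic polynomial $q(t)$ of degree ten, without a term in $t^9$, which has nine distinct nonzero critical values $d_1,\dots,d_9$. Take $\Delta$ so small that it contains none of them, and then choose $p$ as in Section~\ref{sec:jac}. Our base point is
\[
f=p(x)-q(t).
\]
The threefold $X_f$ is the pullback of $Q_p$ under $w=q(t)$. It is smooth, since $c_i\ne d_j$. Near each root $t_k$ of $q$ it contains a copy of $Q_p|_\Delta$, and hence a copy $M_k$ of $M$.

Choose simple paths $\lambda_j$ from $0$ to $d_j$ which meet each other and the $\gamma_i$ only at $0$. The two lifts of $\lambda_j$ which end at the critical point of $q$ form an arc $e_j$ joining two roots. The preimage of $\bigcup\lambda_j$ is contractible, since this union is a tree containing all the critical values of $q$. Therefore the nine arcs form a tree with vertices $t_1,\dots,t_{10}$. We number them so that $e_1$ is the only edge at $t_1$.

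Over this tree the fibration is pulled back from $\bigcup\lambda_j$, and so is trivialized with fibre $F$. Attach to the tree the lift of each $\gamma_i$ at each $t_k$. These forty branches end at the forty critical values of $X_f\to\C$. So $P$ is homotopy equivalent to $F$ with forty thimbles, and
\[
H_n(P,F)=\bigoplus_{k=1}^{10}\bigoplus_{i=1}^4E_i^{n-1}.
\]
We write $\alpha_{(i,k)}$ for the element $\alpha\in E_i^{n-1}$ placed in the summand $(i,k)$. The boundary map to $\wedge^{n-1}V$ is the sum of the components. Let $Z_n$ be its kernel.

\begin{lem}\label{homP}
The manifold $P$ is simply connected and has torsion-free homology. We have $H_3(P)=Z_3$, and exact sequences
\[
0\to\Z g\to H_2(P)\to Z_2\to0,\qquad 0\to\Z[F]\to H_4(P)\to Z_4\to0 .
\]
A class $a\wedge b\in H_2(F)$ maps to $\IP{a,b}g$, and $H_3(F)$ maps to zero.
\end{lem}

\begin{proof}
The thimbles kill the generators $v_i$ of $\pi_1(F)$. The rest follows from \eqref{sums} and the exact sequence of $(P,F)$.
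\end{proof}

A diffeomorphism $\varphi$ which is the identity on $\del P$ has \emph{variation maps}
\[
\var_n\varphi:H_n(P,\del P)\to H_n(P),\qquad[c]\mapsto[\varphi(c)-c].
\]
If $\varphi$ is supported in a compact 6-dimensional submanifold $N$, then $\var_n\varphi$ is the composite of restriction to $H_n(N,\del N)$, the variation in $N$, and inclusion. By the Picard--Lefschetz formula, the Dehn twist in the cotangent disc bundle $D^*S^n$ has variation an isomorphism in degree $n$ and zero in the other degrees. We shall use three kinds of diffeomorphism.

\begin{proposition}[Fibred twists]\label{bott}
Let $1\le i\le4$, and let $e_j$ join $t_k$ to $t_l$. The group $\Gamma$ contains an element $\psi_{ij}$, supported in a submanifold $N_{ij}\cong T^2\times D^*S^2$, which is the product of the identity and the Dehn twist. For $n=2,3,4$, the group $H_{n-2}(T^2)\otimes H_2(S^2)$ maps isomorphically onto
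\[
B_{ij}^n=\{\alpha_{(i,k)}-\alpha_{(i,l)}:\alpha\in E_i^{n-1}\}\subset Z_n .
\]
\end{proposition}

\begin{proof}
On monic polynomials of degree ten with no term in $t^9$ and nine distinct critical values, the map to the set of critical values is a covering of the configuration space \cite{Lo}. So we can deform $q$ in such a way that $d_j$ travels back along $\lambda_j$ to $0$, and then along $\gamma_i$ to $c_i$, while the other critical values stay fixed. The pullback of $Q_p$ is smooth until the last moment.

Let $q_*$ be the final polynomial, and write $q_*=c_i+z_3^2$ near the relevant critical point. By Lemma~\ref{thimble}, the family of threefolds defined by $q_*+\varepsilon$ is, near its singular locus,
\[
T_i\times\{z_1z_2-z_3^2=\varepsilon\}.
\]
The monodromy around $\varepsilon=0$ is therefore the product of the identity and a Dehn twist. Transporting it back to the base point gives $\psi_{ij}$.

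At each moment of the deformation, the untravelled part of the path lifts to an arc through the critical point of $q$. The thimble of $Q_p$ over that part lifts to its double, a copy of $T^2\times S^2$ over this arc. These submanifolds vary continuously, and near the end they are the vanishing cycles of the local model. At the start the double consists of the thimbles $(i,k)$ and $(i,l)$, joined by a cylinder over $e_j$. This gives the homology classes.
\end{proof}

Varying $p$ alone twists all ten copies of $M$ at once. The other parameters allow us to twist them separately.

\begin{proposition}[Dehn twists]\label{dehn}
For every $k$, the group $\Gamma$ contains the Dehn twist along any vanishing sphere in $M_k$.
\end{proposition}

\begin{proof}
Let the sphere be defined by a path ending at a binodal quintic $p_1$, whose critical points $x',x''$ have the common value $c$. Subtracting $q$ gives a path in $\mathcal A$, which lies in $\U$ except for its end $f_1=p_1-q$. The threefold $X_{f_1}$ has ten nodes, one over each solution $t_l'$ of $q(t)=c$, where $t_l'$ is close to $t_l$.

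For $f$ near $f_1$, the Morse lemma with parameters puts $X_f$ near the $l$-th node in the form $z_1z_2+z_3z_4=s_l(f)$. The function $s_l$ has nonzero differential, as one sees by varying $b_4$ in \eqref{A3}. The monodromy of a loop in $\U$ near $f_1$ is the product of the ten local Dehn twists, each raised to the winding number of the corresponding $s_l$.

Near the $l$-th node, Mumford's chart is given by $y_1^2=f(x_1,t)$ and $y_2^2=f(x_2,t)$, with $\del f/\del t\neq0$. So $s_l(f)=0$ if and only if, for some $t$ near $t_l'$, the quintic $f(\cdot,t)$ has double roots near both $x'$ and $x''$. The two corresponding critical values of $p_1+\mu x$ differ by $\mu(x'-x'')+O(\mu^2)$. It follows that, for small $\varepsilon\ne0$, the polynomial
\[
f_1+\varepsilon(t-t_k')x
\]
satisfies $s_k=0$ and $s_l\ne0$ for all $l\ne k$. A small meridian of $\{s_k=0\}$ at this point has the $k$-th twist as its monodromy. Transport it back along the given path.
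\end{proof}

For $\alpha\in H_n(A)$, write $\alpha\times\sigma\in H_{n+1}(P)$ for the image of its product with the circle factor of $\del P=A\times S^1$. We use the notation $\IP{\cdot,\cdot}$ and $\Omega$ on $H_1(A)$ as well; both are preserved by parallel transport.

\begin{proposition}[The boundary twist]\label{rim}
For $u\in H_1(A)$, put $\rho_2=u\times\sigma$ and $\rho_4=(u\wedge\Omega)\times\sigma$. Then
\[
(\var_2\beta_u)(z)=\pm(z\cdot\rho_4)\,g\pm(z\cdot[F])\,\rho_2,\qquad\var_3\beta_u=0 .
\]
One can choose $u$ so that the $(1,1)$-components of $\rho_2$ and $\rho_4$ generate $E_1^1$ and $E_1^3$ respectively.
\end{proposition}

\begin{proof}
Shrink the boundary circle of the base onto the tree with its forty branches. The circle then makes one excursion around each branch. Let $\alpha'\in\wedge^nV$ be the result of transporting $\alpha\in H_n(A)$ to the start of the excursion $(i,k)$. The cycle swept out during this excursion has boundary $\tau_i\alpha'-\alpha'$, where $\tau_i$ is induced by the transvection $a\mapsto a\pm\IP{a,v_i}v_i$. The boundary map is injective on each summand of $H_{n+1}(P,F)$. So the $(i,k)$-component of $\alpha\times\sigma$ is $\pm(\tau_i\alpha'-\alpha')$.

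Choose $u$ which is transported to $v_2$ at the start of the excursion $(1,1)$. The required components are then $\pm v_1$ and $\pm v_1\wedge\Omega$.

The same description shows that $a\mapsto a\times\sigma$ is injective as a map $H_1(A)\to Z_2$. Indeed, if all components vanish, the transported class is unchanged by every excursion. It is then orthogonal to every $v_i$, and hence zero.

Represent $z\in H_n(P,\del P)$ by a cycle which is a product in the collar. Then $(\var_n\beta_u)(z)$ is the image in $P$ of $\pm u\wedge\del z$, the product being taken in the torus $\del P$. For $n=2$, write $\del z=a+\ell\sigma$ with $a\in H_1(A)$ and $\ell\in\Z$. The image of $u\wedge\del z$ is $\IP{u,a}g+\ell\rho_2$. Computing intersections in $\del P$ gives $z\cdot\rho_4=\pm\IP{u,a}$ and $z\cdot[F]=\pm\ell$.

For $n=3$, write $\del z=\alpha+a\times\sigma$ with $\alpha\in H_2(A)$. This class vanishes in $H_2(P)$, so $a=0$ by the injectivity just proved. Thus $u\wedge\del z$ lies in $H_3(A)$, which maps to zero by Lemma~\ref{homP}.
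\end{proof}

\section{Examples}\label{sec:ex}

We now combine the three kinds of twist. The homology of an open book is computed from its variation, and we recall the two classical facts that we need; compare \cite[Chapter 2]{AGV}.

\begin{lem}\label{var}
\begin{itemize}
\item[i)] If $\var_2\varphi$ is an isomorphism, then $Y=Y(P,\varphi)$ is 2-connected and $H_3(Y)=\operatorname{coker}\var_3\varphi$.
\item[ii)] Let $\varphi=\varphi_r\cdots\varphi_1$, and suppose that $\var_n\varphi_m=\iota_m\kappa_m$ for maps
\[
H_n(P,\del P)\xrightarrow{\ \kappa_m\ }L_m\xrightarrow{\ \iota_m\ }H_n(P).
\]
Put $\kappa=(\kappa_m)$ and $\iota=\sum\iota_m$. Then $\var_n\varphi=\iota\Upsilon\kappa$ for an automorphism $\Upsilon$ of $\bigoplus L_m$.
\end{itemize}
\end{lem}

\begin{proof}
i) Since $P$ is simply connected and $\del P$ is connected, $Y$ is simply connected and $H_1(P,\del P)=0$. Cutting along a page gives $H_{n+1}(Y,P)\cong H_n(P,\del P)$, and the connecting map to $H_n(P)$ is the variation. Now use the exact sequence of $(Y,P)$.

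ii) Let $j:H_n(P)\to H_n(P,\del P)$ be the natural map. The definition gives
\[
\var(\varphi\psi)=\var\varphi+\var\psi+(\var\varphi)\,j\,(\var\psi).
\]
By induction, $\var_n\varphi$ is the sum of the composites $\iota_{m_s}\kappa_{m_s}j\cdots j\,\iota_{m_1}\kappa_{m_1}$ over all nonempty sequences $m_1<\dots<m_s$. This has the stated form, with $\Upsilon$ block triangular and equal to the identity on the diagonal.
\end{proof}

\begin{proposition}\label{sphere}
Let $\varphi\in\Gamma$ be the product, in any order, of
\begin{itemize}
\item the 35 fibred twists $\psi_{ij}$ with $(i,j)\ne(1,1)$;
\item the Dehn twists along the two spheres $S',S''\subset M_1$ of Lemma~\ref{milnor};
\item the Dehn twists along three vanishing spheres forming a basis of $H_3(M_2)$.
\end{itemize}
Choose $u$ as in Proposition~\ref{rim}. Then $Y(P,\beta_u\varphi)$ is a homotopy 7-sphere.
\end{proposition}

\begin{proof}
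Let $B^n\subset Z_n$ be the sum of the 35 groups $B_{ij}^n$. The sum is direct, because the $e_j$ form a tree. Removing $t_1$ and $e_1$ leaves a tree on the other nine vertices. Hence $B^n$ consists exactly of the elements whose $(1,1)$-component vanishes and whose components $(i,k)$ add up to zero for each fixed $i$.

\emph{Degree two.} For $n=2,4$, the last condition holds on all of $Z_n$, by \eqref{sums}. So $B^n$ is the kernel of the $(1,1)$-component $Z_n\to E_1^{n-1}\cong\Z$. By Lemma~\ref{homP} and Propositions~\ref{bott} and~\ref{rim}, we obtain bases
\[
[S^2]_{ij},\ g,\ \rho_2\ \text{ of }H_2(P),\qquad
[T^2\times S^2]_{ij},\ \rho_4,\ [F]\ \text{ of }H_4(P),
\]
where the subscripts refer to the 35 submanifolds $N_{ij}$.

The five Dehn twists have $\var_2=0$, while
\[
(\var_2\psi_{ij})(z)=\pm\big(z\cdot[T^2\times S^2]_{ij}\big)\,[S^2]_{ij}.
\]
Together with the formula for $\var_2\beta_u$, this puts us in the situation of Lemma~\ref{var}~ii), with $\bigoplus L_m=\Z^{37}$. Up to signs, $\iota$ is given by the basis of $H_2(P)$, and $\kappa$ is intersection with the basis of $H_4(P)$. By Poincar\'e--Lefschetz duality, $\kappa$ is an isomorphism. Hence $\var_2(\beta_u\varphi)$ is an isomorphism.

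\emph{Degree three.} Let $Z_3'\subset Z_3=H_3(P)$ be the kernel of the $(1,1)$-component. Summing over $k$ defines a map $Z_3'\to H_3(Q_p)$, with the target described by \eqref{H3Q}, and its kernel is $B^3$. The image of $H_3(M_2)$ lies in $Z_3'$ and maps isomorphically onto $H_3(Q_p)$, by Lemma~\ref{milnor}. By the same lemma, the $(1,1)$-components of $S',S''\subset M_1$ form a basis of $E_1^2$. Therefore
\[
H_3(P)=B^3\oplus H_3(M_2)\oplus\Z[S']\oplus\Z[S''] .
\]

Let $N$ run over the forty submanifolds $T^2\times D^*S^2$ and $D^*S^3$ which support the factors of $\varphi$. We have just shown that the inclusions give an isomorphism $\iota:\bigoplus H_3(N)\to H_3(P)$. All the homology groups involved are torsion-free, so the restriction map $H^3(P)\to\bigoplus H^3(N)$ is an isomorphism too. By duality, this is the restriction map
\[
H_3(P,\del P)\longrightarrow\textstyle\bigoplus H_3(N,\del N).
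\]
Each local variation $H_3(N,\del N)\to H_3(N)$ is an isomorphism, by the Picard--Lefschetz and K\"unneth formulas. Since $\var_3\beta_u=0$, Lemma~\ref{var}~ii) shows that $\var_3(\beta_u\varphi)$ is an isomorphism.

By Lemma~\ref{var}~i), the closed 7-manifold $Y(P,\beta_u\varphi)$ is 3-connected. It is therefore a homotopy sphere.
\end{proof}

We do not need to determine which homotopy sphere this is, since a further change of monodromy produces all of them.

\begin{theorem}\label{main}
Every smooth homotopy 7-sphere, and in particular the standard sphere $S^7$, admits a Levi-flat CR structure of class $C^\infty$. It can be chosen to be a K\"ahler foliation with finitely many compact leaves, all of them complex tori.
\end{theorem}

\begin{proof}
Let $Y=Y(P,\beta_u\varphi)$ be the homotopy sphere of Proposition~\ref{sphere}. Oriented homotopy 7-spheres form a cyclic group $\Theta_7$ of order 28 under connected sum \cite{KM}. Proposition~\ref{exotic} in the Appendix provides $\psi\in\Gamma$ and a generator $\Sigma$ of $\Theta_7$ such that
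\[
Y(P,\beta_u\varphi\psi^k)\cong Y\,\#\,k\Sigma .
\]
These manifolds exhaust $\Theta_7$, and Theorem~\ref{book} applies to each of them.
\end{proof}

\begin{ex}
In Proposition~\ref{sphere}, replace one of the five Dehn twists by its $k$-th power, where $k\ge0$. A 3-sphere has zero self-intersection, so this multiplies the variation of that factor by $k$. Lemma~\ref{var} then gives a closed 2-connected 7-manifold with $H_3\cong\Z/k\Z$, and by Theorem~\ref{book} it has a K\"ahler foliation.
\end{ex}

\begin{remark}
Sections~\ref{sec:fol} and~\ref{sec:log} work in any odd dimension. The vanishing spheres of Section~\ref{sec:jac}, however, are special to genus two, where a curve with two nodes gives an isolated singular point of the Jacobian fibration. Our argument does not decide the existence of Levi-flat structures on spheres of dimension nine or more.
\end{remark}

\appendix
\section{Appendix -- The smooth structure}

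\begin{proposition}\label{exotic}
There are $\psi\in\Gamma$ and a generator $\Sigma$ of $\Theta_7$ such that $Y(P,\phi\psi)\cong Y(P,\phi)\#\Sigma$ for every diffeomorphism $\phi$ of $P$ which is the identity near the boundary.
\end{proposition}

\begin{proof}
The $A_2$ singularity $z_0^3+z_1^2+z_2^2+z_3^2$ occurs in the deformation \eqref{A3}. So its Milnor fibre $N$ embeds in $M_1$, and its monodromy $h$, extended by the identity, is a product of Dehn twists along vanishing spheres. By Proposition~\ref{dehn}, we have $h\in\Gamma$. Put $\psi=h^6$.

We claim that $\psi$ is isotopic in $N$, relative to the boundary, to a diffeomorphism supported in a disc. The manifold $N$ is the plumbing of two copies of the trivial bundle $D^*S^3$, so it is $S^3\times S^3$ with an open disc removed. The singularity is weighted homogeneous of degree six, with weights $(2,3,3,3)$. Hence $h^6$ is isotopic to a diffeomorphism supported in a collar $S^5\times[0,1]$ of $\del N$.

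The collar is simply connected and six-dimensional, so after a further isotopy this diffeomorphism fixes an arc $\{*\}\times[0,1]$ pointwise. It acts on the normal framing of the arc by an element of $\pi_1SO(5)=\Z/2$. We can change this element by composing with the twist of the collar given by a generating loop of $SO(5)\subset SO(6)$. That twist is isotopic to the identity in $N$ relative to the boundary, because the loop extends to a circle action on $N$: rotate one factor $S^3$ in a coordinate plane, with the removed disc centred at a fixed point. We may therefore assume that $\psi$ is the identity near the arc. The complement in the collar of a tubular neighbourhood of the arc is a disc, which proves the claim.

A diffeomorphism supported in a 6-disc determines a twisted sphere $\Sigma\in\Theta_7$. Composing the monodromy of an open book with it amounts to cutting along this disc in one page and regluing, which is connected sum with $\Sigma$. This holds for the page $P$ and equally for the page $N$. In particular,
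\[
Y(N,h^5)\cong Y(N,h^{-1})\,\#\,\Sigma .
\]
By Milnor's fibration theorem $Y(N,h)$ is the standard sphere, and so is its mirror image $Y(N,h^{-1})$. The manifold $Y(N,h^5)$ is the five-fold cyclic cover of $S^7$ branched along the link of the singularity. This is the Brieskorn sphere with exponents $(2,2,2,3,5)$, which generates $\Theta_7$ \cite{Br}. Hence $\Sigma$ is a generator.
\end{proof}

\end{document}
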